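\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\PM}{{\mathbb P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Dd}{{\cal D}}
\newcommand{\Hh}{{\cal H}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Rr}{{\cal R}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Uu}{{\cal U}}
\newcommand{\Zz}{{\cal Z}}
\newcommand{\nn}{{\mathfrak n}}
\newcommand{\one}{{\bf 1}}
\newcommand{\ii}{{\imath}}
\newcommand{\BV}{{\rm BV}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Proof}{\noindent{\bf Proof.} }
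\newcommand{\ProofOf}[1]{\noindent{\bf Proof} of #1. }
\newcommand{\QED}{\hfill$\Box$\par\vspace{.2cm}}

\title{Exact oscillation theory and the density of states\\
of high dimensional random operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For Jacobi operators with entries affiliated with a finite von Neumann algebra, an exact formula relates the integrated density of states to the rotation number of the Pr\"ufer phase. It needs neither boundedness nor invertibility of the entries, and it leads to optimal error bounds. For the Anderson model with a compactly supported Riemann integrable single-site density, the relation can moreover be differentiated: in every dimension and at every disorder strength, the phase velocity converges uniformly to the density of states. In particular, the density of states is continuous.
\end{abstract}

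\section{Overview}
\label{sec-main}

Counting eigenvalues by following the phase of a solution goes back to Sturm. For ergodic operators in one dimension, this method identifies the integrated density of states (IDOS) with a rotation number \cite{JM,DS}. If the coefficients are matrices, the Pr\"ufer phase is a unitary matrix and the count becomes an intersection number \cite{Bot,SB}. More recent results for finite dimensional fibers can be found in \cite{SU,LW}.

\vspace{.2cm}

The step to infinite dimensional fibers was taken by Gro{\ss}mann, Schulz-Baldes and Villegas-Blas \cite{GSV}. They regard a random operator on $\{1,\ldots,N\}\times\ZM^d$ as a Jacobi operator with covariant entries. Their main theorem states that its IDOS differs by at most $C/N$ from the rotation number of the Pr\"ufer phase, which is a spectral flow of type II$_1$ (see \cite{DSW} for this notion). The entries have to be local, i.i.d.\ and bounded, the off-diagonal ones must have bounded inverses, and the same bounds are imposed on finite volume restrictions. Here this theorem is strengthened in two ways. First, the estimate is replaced by an identity that needs none of these hypotheses, and the optimal constants are determined. Second, for the Anderson model the convergence is shown to hold for the derivatives in the energy, so that oscillation theory computes the density of states (DOS) itself.

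\vspace{.2cm}

The framework is the following. Let $\Mm$ be a von Neumann algebra on a Hilbert space $\Hh$ with a faithful normal tracial state $\Tt$. Let $\Uu$ be the $*$-algebra of closed, densely defined operators affiliated with $\Mm$. The setting of \cite{GSV} is recovered by taking the weak closure of the covariant operators on $\ell^2(\ZM^d)$ and the trace per unit volume $\Tt(A)=\EE\,\langle 0|A_\omega|0\rangle$. Given arbitrary $V_n=V_n^*\in\Uu$ and $T_n\in\Uu$, a selfadjoint Jacobi operator on $\Hh^N$ is defined by
$$
(H_N\phi)_n\;=\;T_n^*\phi_{n-1}+V_n\phi_n+T_{n+1}\phi_{n+1}\;,
\qquad \phi_0=\phi_{N+1}=0\;.
$$
Let $W:\Hh\to\Hh^N$ be the embedding of the last fiber and $P=WW^*$. Some states may never reach this fiber. They form the range of $Q_N$, the largest projection in $M_N(\Mm)$ that commutes with $H_N$ and satisfies $Q_NW=0$. With $\Tt_N=\Tr_N\otimes\Tt$, the IDOS and the contribution of these states to it are
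$$
\Nn_N(E)\;=\;\frac1N\,\Tt_N\big(\chi(H_N\leq E)\big)\;,
\qquad
\Dd_N(E)\;=\;\frac1N\,\Tt_N\big(Q_N\,\chi(H_N\leq E)\big)\;.
$$
The Pr\"ufer phase and its velocity can be defined without transfer operators.

\begin{proposi}
\label{prop-def}
For each $E\in\RM$ there is a unique $X^E\in\Uu^N$ with $(E-H_N+\ii P)X^E=W$ and $Q_NX^E=0$. Set
$$
U^E_N\;=\;\one-2\ii\,W^*X^E\;,\qquad S^E_N\;=\;\frac2N\,(X^E)^*X^E\;.
$$
Then $U^E_N$ is a unitary in $\Mm$. If all $T_n$ are injective, then $Q_N=0$. If $V_n$, $T_n$ and $T_n^{-1}$ are bounded, then $U^E_N$ is the Pr\"ufer phase of {\rm \cite{GSV}} and $S^E_N=\frac{1}{\ii N}(U^E_N)^*\partial_EU^E_N$ is its phase velocity.
\end{proposi}

As in \cite{GSV}, the rotation number is
$$
\Rr_N(E)\;=\;\frac1{2\pi}\int_{-\infty}^E de\;\Tt(S^e_N)\;.
$$

\begin{theo}
\label{theo-exact}
Let $\Arg$ take values in $[-\pi,\pi)$. For all $N\geq1$ and $E\in\RM$,
\begin{equation}
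\label{eq-exact}
\Nn_N(E)\;=\;\Rr_N(E)\,-\,\frac1{2\pi N}\,\Tt\big(\Arg U^E_N\big)\,+\,\Dd_N(E)\;.
\end{equation}
If $Q_N=0$, in particular if all $T_n$ are injective, then
\begin{equation}
\label{eq-half}
\big|\Nn_N(E)-\Rr_N(E)\big|\;\leq\;\frac1{2N}\;,
\qquad
\Tt_N\big(\chi(H_N=E)\big)\;=\;\Tt\big(\chi(U^E_N=-1)\big)\;.
\end{equation}
\end{theo}

The bound is attained at every eigenvalue of a scalar Jacobi matrix. Formula \eqref{eq-exact} also shows exactly when the conclusion of \cite{GSV} holds: one has $\sup_E|\Nn_N(E)-\Rr_N(E)|\leq C/N$ for some $C$ if and only if $\sup_N\Tt_N(Q_N)<\infty$. For matrix entries with invertible $T_n$, the identity can be read off from \cite[Theorem~1]{SB}. The present proof combines a Birman-Schwinger argument with an average over Cauchy distributed boundary conditions. Both are known tools of spectral shift theory \cite{GM}. The closest result in finite von Neumann algebras is the Birman-Krein formula of \cite{KMS}.

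\vspace{.2cm}

The entries are called stationary if a trace preserving automorphism of $\Mm$ maps $V_n$ to $V_{n+1}$ and $T_n$ to $T_{n+1}$ for all $n$. This includes i.i.d.\ entries.

\begin{theo}
\label{theo-stat}
For stationary entries, $\Nn(E)=\lim_{N\to\infty}\Nn_N(E)$ exists uniformly in $E$, and
\begin{equation}
\label{eq-stat}
\big|\Nn(E)-\Rr_N(E)-\Dd_N(E)\big|\;\leq\;\frac1N-\frac1{2N^2}\;.
\end{equation}
For every $N\geq1$ this bound is optimal, even for bounded scalar entries with bounded $T_n^{-1}$.
\end{theo}

The last result concerns the Anderson model in dimension $D=d+1\geq1$. Here $T_n=\one$ and $H_N=\Delta+v$ on $\{1,\ldots,N\}\times\ZM^d$, where $\Delta$ is the adjacency operator and the $v_x$ are i.i.d.\ with density $\rho$. The open set
$$
\Oo\;=\;\{E\in\RM\,:\,\dist(E,\supp\rho)<2D\}
$$
is the almost sure spectrum on $\ZM^D$ with finitely many band edges removed.

\begin{theo}
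\label{theo-DOS}
Let $\rho$ be compactly supported and Riemann integrable. Then $\Nn\in C^1(\RM)$ and
$$
\lim_{N\to\infty}\;\sup_{E\in\RM}\;\Big|\frac1{2\pi}\,\Tt(S^E_N)-\Nn'(E)\Big|\;=\;0\;.
$$
If $\rho$ is of bounded variation, $I\subset\Oo$ is compact and $0<\alpha<\frac12$, then $\Nn'$ is $\alpha$-H\"older continuous on $I$ and
$$
\sup_{E\in I}\;\Big|\frac1{2\pi}\,\Tt(S^E_N)-\Nn'(E)\Big|\;\leq\;C\,N^{-\frac{\alpha}{1+\alpha}}\;.
$$
\end{theo}

This covers the uniform distribution of any width. Unlike the constants in Theorems~\ref{theo-exact} and \ref{theo-stat}, the exponents are not claimed to be optimal, and we do not prove a rate $1/N$. Some hypothesis on the potential is needed: for $d=0$, $v=0$ and $E=1$, the sequence $S_N^E$ has the two accumulation points $\frac23$ and $\frac43$.

\vspace{.2cm}

Wegner \cite{Weg} showed that the DOS is bounded. Further regularity is known in dimension one \cite{ST}, at large disorder and in the localized regime \cite{CFS,BCKP,DKM}, and for Cauchy and related heavy-tailed potentials \cite{Llo,DFS}. The behavior at the bottom of the spectrum is studied in \cite{CGK}, and \cite{KM} is a survey. We know of no earlier proof that the DOS is continuous on all of $\RM$ for a compactly supported density at small disorder in $D\geq2$. Localization is not used here, so the result also applies where absolutely continuous spectrum has been announced \cite{OAI}.

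\vspace{.2cm}

The proof of Theorem~\ref{theo-DOS} starts from Lloyd's observation \cite{Llo} that averaging over a Cauchy variable makes the potential complex, that is, absorbing. A compactly supported law has no Cauchy component. However, with small probability the potential in a block produces a bound state near a given energy, and then the self-energy at the center of the block is approximately known. For such self-energies, a signed real law imitates an absorbing potential to very high accuracy. The averaged Green function is therefore almost that of a model with sparse absorbing sites, and the flux into these sites controls the energy derivative. Section~\ref{sec-finite} carries this out. It does not depend on Section~\ref{sec-Pruefer}, which contains the oscillation theory.

\section{Preliminaries}
\label{sec-prelim}

\subsection{Affiliated operators}

We use the following standard facts \cite{MvN,FK}. Sums and products in $\Uu$ are the closures of the usual ones. Symmetric elements are selfadjoint, and an element is invertible in $\Uu$ if and only if it is injective. Multiplication by invertible elements preserves the traces of the kernel and range projections. All this also holds for matrices over $\Uu$ and for their corners. We write $\|A\|_2^2=\Tt(A^*A)$ and, for selfadjoint $A$, $\ind(A)=\Tt(\chi(A\geq0))$. For matrices, the unnormalized trace is used.

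\begin{lemma}
\label{lem-ind}
The map $\ind$ is monotone, and $\ind(Y^*AY)=\ind(A)$ for invertible $Y$. If $A'$ is the compression of $A$ to the range of a projection $e$, then
$\ind(A')\leq\ind(A)\leq\ind(A')+\Tt(\one-e)$.
\end{lemma}

\Proof If $q$ is a projection with $qAq\geq0$, then $q\wedge\chi(A<0)=0$ and thus $\Tt(q)\leq\ind(A)$. Hence $\ind(A)$ is the maximum of $\Tt(q)$ over all such $q$. This gives the monotonicity and the first inequality. For the invariance, pass from $q$ to the range projection of $Yq$. For the second inequality, pass from $q$ to $q\wedge e$.
\QED

\subsection{Green functions on boxes}

Let $\Lambda\subset\ZM^D$ be a finite box with at least two sites, and let $P$ here denote the projection on one of its faces. For a complex potential with $\im v_x\leq0$ and for $0<\im z\leq1$, set
$$
K_\Lambda\;=\;\Delta-\ii P+v\;,\qquad G\;=\;(K_\Lambda-z)^{-1}\;,\qquad \Gamma\;=\;\im z+P+|\im v|\;.
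$$
The matrix $G$ is symmetric and $\im G=G^*\Gamma G$. Therefore
\begin{equation}
\label{eq-Ward}
\im\Tr G\;\geq\;\sum_{y\in\Lambda}|\im v_y|\;\|G\delta_y\|^2\;.
\end{equation}
Conjugation with $e^{c\im z\,|\cdot-x'|}$ changes $\Delta$ by at most $\frac12\im z$ in norm if $c=c(D)$ is small. This gives the Combes-Thomas bound
\begin{equation}
\label{eq-CT}
|G_{xx'}|\;\leq\;\frac2{\im z}\;e^{-c\im z\,|x-x'|}\;.
\end{equation}
It also holds for the Green function $G^{(y)}$ of $\Lambda\setminus\{y\}$, which is extended by zero. Put $a=a_y=\delta_y-G^{(y)}\Delta\delta_y$. The Schur complement formula (see \cite{AW}) provides a self-energy $\Sigma=\Sigma_y(z)$ with
\begin{equation}
\label{eq-Schur}
G\;=\;G^{(y)}+\frac{a\,a^t}{v_y-\Sigma}\;,\qquad (K_\Lambda-z)\,a\;=\;(v_y-\Sigma)\,\delta_y\;.
\end{equation}
Neither $a$ nor $\Sigma$ depends on $v_y$, and $a(y)=1$. Pairing the second identity with $a$ shows
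\begin{equation}
\label{eq-Sigma}
\partial_z\Sigma\;=\;a^ta\;,\qquad
\im\Sigma\;\geq\;\im z\,\|a\|^2+\sum_{x\neq y}|\im v_x|\,|a(x)|^2\;.
\end{equation}

From now on, $\EE$ is the average over i.i.d.\ real $v_x$ with a bounded density $\rho$, and $I_0$ is a compact interval containing $\supp\rho$. Integrating over $v_y$ gives Wegner's bound $\EE\im G_{yy}\leq\pi\|\rho\|_\infty$. It remains valid, with another constant, if $v_y$ is frozen. Set
$$
k_\Lambda(t,z)\;=\;\frac1{\pi|\Lambda|}\sum_{y\in\Lambda}\EE\;\im\frac1{t-\Sigma_y(z)}\;.
$$

\begin{lemma}
\label{lem-Wegner}
For $t\in I_0$ and $z$ in a bounded set, $0\leq k_\Lambda(t,z)\leq C$ uniformly in $\Lambda$.
\end{lemma}

\Proof Set $v_y=t$ and choose a neighbor $x$ of $y$. Then $(K_\Lambda-z)\delta_x=\delta_y+\varphi$, where $\varphi$ is bounded and supported on the sites $x'\neq y$ at distance at most $1$ from $x$. Thus $G\delta_y=\delta_x-G\varphi$ and
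$$
\im G_{yy}\;=\;\|\Gamma^{1/2}G\delta_y\|^2\;\leq\;C\Big(1+\sum_{x'}\im G_{x'x'}\Big)\;.
$$
Now integrate each summand over $v_{x'}$.
\QED

\subsection{Averages of fractional linear functions}

The next lemma is a version of the decoupling inequalities of \cite{AM}.

\begin{lemma}
\label{lem-dec}
Let $f$ be a vector-valued function of $n$ variables in the closed lower half-plane. Suppose that in each variable $t$ separately it has the form $f_0+f_1(t-\zeta)^{-1}$ with $\im\zeta>0$. Let $M(f)$ be the maximum of $\|f\|$ on $\{-\ii,-2\ii\}^n$. If $0<s<1$ and $\mu$ is a product of uniform laws on subintervals of $I_0$ of length $2\epsilon$, then
$$
\int\|f\|^s\,d\rho^{\otimes n}\;\leq\;C^n\,M(f)^s\;,\qquad
M(f)^2\;\leq\;\Big(\frac C{\epsilon^2}\Big)^n\int\|f\|^2\,d\mu\;,
$$
where $C$ depends only on $s$, $\rho$ and $I_0$.
\end{lemma}

\Proof By induction it suffices to treat $n=1$. As $(t-\zeta)f(t)$ is affine, one has for $t,t_1,t_2\in I_0\cup\{-\ii,-2\ii\}$
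$$
\|f(t)\|\;\leq\;C\;\frac{1+|\zeta|}{|t-\zeta|}\;\frac{\|f(t_1)\|+\|f(t_2)\|}{|t_1-t_2|}\;.
$$
For the first claim take $t_1=-\ii$ and $t_2=-2\ii$, and use $\int dt\,\rho(t)|t-\zeta|^{-s}\leq C(1+|\zeta|)^{-s}$. For the second take $t\in\{-\ii,-2\ii\}$, so that $|t-\zeta|\geq c\,(1+|\zeta|)$. Then put $t_2=t_1+\epsilon$, square, and average $t_1$ over the left half of the interval.
\QED

\section{Analysis of Pr\"ufer phases}
\label{sec-Pruefer}

In this section $H=H_N$, $K=H-\ii P$ and $Q=Q_N$.

\subsection{Pr\"ufer phases and resolvents}

\begin{lemma}
\label{lem-res}
Suppose that $V_n$, $T_n$, $T_n^{-1}$ and $z$ are bounded by a constant, and that $\im z\geq0$. Then $\|(z-K)^{-1}\|\leq C^N$.
\end{lemma}

\Proof Let $\im z>0$ and $(z-K)\phi=f$. The imaginary part of $\langle\phi|f\rangle$ shows $\|P\phi\|^2\leq\|\phi\|\,\|f\|$. Solving the three-term recursion backwards from the last fiber gives $\|\phi\|\leq C^N(\|P\phi\|+\|f\|)$. Together these imply $\|\phi\|\leq C^N\|f\|$ with a larger $C$. This bound is uniform in $\im z$ and hence extends to real $z$.
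\QED

\ProofOf{Proposition~\ref{prop-def}}
Let $q$ be the kernel projection of $E-K$. The imaginary part of $q(E-K)q=0$ gives $Pq=0$. Hence $Hq=Eq$ and $q\leq Q$. So $E-K$, which commutes with $Q$, has an inverse $R$ in the corner defined by $\one-Q$, and $X^E=RW$. From $R^*-R=2\ii R^*PR$ one gets
\begin{equation}
\label{eq-UR}
(U^E_N)^*\,W^*R\;=\;W^*R^*\;.
\end{equation}
Thus $(U_N^E)^*U_N^E=(U^E_N)^*-2\ii W^*R^*W=\one$. As $\Mm$ is finite, $U^E_N$ is unitary.

Let $W_n$ be the embedding of the $n$-th fiber. If $QW_l=0$ for all $l\geq n$, then $0=HQW_n=QHW_n=QW_{n-1}T_n$. For injective $T_n$ this implies $QW_{n-1}=0$. By induction $Q=0$.

Finally let $V_n$, $T_n$ and $T_n^{-1}$ be bounded. The transfer operators of \cite{GSV} generate the solution $\phi=(\phi_1,\ldots,\phi_N)$ of $(E-H)\phi=W\Phi$ with $\phi_1=\one$, and the Pr\"ufer phase there is $(\Phi-\ii\phi_N)(\Phi+\ii\phi_N)^{-1}$. Since $(E-K)\phi=W(\Phi+\ii\phi_N)$, one has $X^E=\phi\,(\Phi+\ii\phi_N)^{-1}$, so the two definitions agree. By Lemma~\ref{lem-res}, $\partial_EU^E_N=2\ii W^*R^2W$ in norm. Now \eqref{eq-UR} gives the formula for $S^E_N$.
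\QED

\subsection{Dependence on the boundary condition}

For $t\in\RM$, let
$$
\nn_t(E)\;=\;\Tt_N\big(\chi(H+tP\leq E)\big)\;=\;\ind(A_t)\;,\qquad A_t\;=\;E-H-tP\;.
$$
The range of $Q$ contributes $N\Dd_N(E)$ to $\nn_t(E)$ for every $t$, and it does not enter $U^E_N$ or $S^E_N$. The tridiagonal form is not used in the next two proofs. In both of them we may therefore restrict to the range of $\one-Q$ and assume $Q=0$. Let $\kappa(t)=\frac1{\pi(1+t^2)}$ be the Cauchy density.

\begin{proposi}
\label{prop-count}
For all $E\in\RM$,
$$
\int dt\;\kappa(t)\,\nn_t(E)\;-\;\nn_0(E)\;=\;\frac1{2\pi}\,\Tt\big(\Arg U^E_N\big)\;.
$$
If $Q=0$, the kernels of $H-E$ and $U^E_N+\one$ have the same trace.
\end{proposi}

\Proof Write $U_N^E=e^{\ii\theta}$ with $\theta\in[0,2\pi)$. Set $\xi=-\cot\frac\theta2$, with the value $\infty$ where $\theta=0$. Then $W^*RW=\frac\ii2(U_N^E-\one)=(\xi+\ii)^{-1}$. Moreover,
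$$
A_t\;=\;\big(\one-(t+\ii)WW^*R\big)(E-K)\;,\qquad
\one-(t+\ii)W^*RW\;=\;\frac{\xi-t}{\xi+\ii}\;.
$$
For any $Y$ and $Z$, the matrices $(\one-YZ)\oplus\one$ and $\one\oplus(\one-ZY)$ differ by invertible factors. Hence the kernel of $A_t$ has trace $\Tt(\chi(\xi=t))$. For $t=0$ this is the second claim. It also shows that $A_{t_0}$ is invertible for all but countably many $t_0$. Fix such a $t_0$. From $A_{t_0}RW=W\frac{\xi-t_0}{\xi+\ii}$ one obtains $W^*A_{t_0}^{-1}W=(\xi-t_0)^{-1}$.

For $t\neq t_0$, the two Schur complements show that
$$
\begin{pmatrix}A_{t_0}&W\\W^*&\frac1{t-t_0}\end{pmatrix}
\quad\mbox{is congruent to}\quad
A_t\oplus\frac{\one}{t-t_0}
\quad\mbox{and to}\quad
A_{t_0}\oplus\Big(\frac1{t-t_0}-\frac1{\xi-t_0}\Big)\;.
$$
By Lemma~\ref{lem-ind} and an inspection of the cases $t>t_0$ and $t<t_0$,
\begin{align*}
\nn_t(E)-\nn_{t_0}(E)
&\;=\;\Tt\Big(\chi\Big(\frac1{t-t_0}\geq\frac1{\xi-t_0}\Big)\Big)-\chi(t>t_0)\\
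&\;=\;\Tt\big(\chi(t\leq\xi<\infty)\big)-\Tt\big(\chi(t_0\leq\xi<\infty)\big)\;.
\end{align*}
Thus $\nn_t(E)-\Tt(\chi(t\leq\xi<\infty))$ does not depend on $t$. The Cauchy average of $\chi(t\leq\xi<\infty)$ is $\frac\theta{2\pi}$, and its value at $t=0$ is $\chi(\theta\geq\pi)$. The difference of these is $\frac1{2\pi}\Arg U^E_N$.
\QED

\subsection{The rotation number as an average}

Let $\im z>0$. The function $t\mapsto(H+tP-z)^{-1}$ is bounded and holomorphic in the lower half-plane, so that
\begin{equation}
\label{eq-Lloyd}
\int dt\;\kappa(t)\,(H+tP-z)^{-1}\;=\;(K-z)^{-1}\;.
\end{equation}

\begin{proposi}
\label{prop-average}
For all $E\in\RM$, one has $\int dt\,\kappa(t)\,\nn_t(E)=N\big(\Rr_N(E)+\Dd_N(E)\big)$.
\end{proposi}

\Proof Assume $Q=0$. The contraction semigroup $Z_s=e^{-\ii sK}$ satisfies
$$
\one-Z_sZ_s^*\;=\;2\int_0^sdr\,Z_rPZ_r^*\;,\qquad
\one-Z_s^*Z_s\;=\;2\int_0^sdr\,Z_r^*PZ_r\;.
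$$
We first show that the decreasing strong limit $Y=\lim_{s\to\infty}Z_sZ_s^*$ vanishes. As $Z_sYZ_s^*=Y$, one has $\Tt_N(Y(\one-Z_s^*Z_s))=0$. Hence $PZ_rY=0$ for all $r\geq0$, and Duhamel's formula gives $Z_rY=e^{-\ii rH}Y$. Let $q$ be the projection on the closed span of the ranges of these operators. Then $Pq=0$ and $e^{-\ii rH}qe^{\ii rH}\leq q$ for $r\geq0$. Both sides have the same finite trace, so they are equal and $q$ commutes with $H$. Thus $q\leq Q=0$ and $Y=0$. Consequently
$$
2\int_0^\infty ds\;\|Z_sW\|_2^2\;=\;\Tt_N(\one)\;.
$$

Now $X(z)=(z-K)^{-1}W=-\ii\int_0^\infty ds\,e^{\ii zs}Z_sW$. By Plancherel's theorem, $E\mapsto X(E+\ii\eta)$ converges as $\eta\downarrow0$ in $L^2(\RM)$, with values in the Hilbert space defined by $\|\cdot\|_2$. The limit $\widetilde X$ satisfies $\int dE\,\|\widetilde X(E)\|_2^2=\pi\,\Tt_N(\one)$. Along a subsequence the convergence holds for almost every $E$. Passing to the limit in
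$$
X(z)+(z-\ii)(\ii-K)^{-1}X(z)\;=\;(\ii-K)^{-1}W
$$
gives $(E-K)\widetilde X(E)=W$. Hence $\widetilde X(E)=X^E$ almost everywhere.

Let $\bar\nn$ be the measure with distribution function $\int dt\,\kappa(t)\nn_t$. By \eqref{eq-Lloyd}, its Poisson integral at $z=E+\ii\eta$ is
$$
\frac1\pi\,\im\Tt_N\big((K-z)^{-1}\big)\;=\;\frac1\pi\,\|X(z)\|_2^2+\frac\eta\pi\,\|(K-z)^{-1}\|_2^2\;\geq\;\frac1\pi\,\|X(z)\|_2^2\;.
$$
Letting $\eta\downarrow0$ shows $\bar\nn(dE)\geq\frac1\pi\|X^E\|_2^2\,dE=\frac N{2\pi}\Tt(S^E_N)\,dE$. Both measures have total mass $\Tt_N(\one)$, so they coincide.
\QED

\section{Finite volume estimates for the Anderson model}
\label{sec-finite}

Let $\rho$ be as in Theorem~\ref{theo-DOS} and fix $E_0\in\Oo$. Constants may depend on $D$, $\rho$, $E_0$ and $\alpha$, but not on the box $\Lambda$.

\subsection{Bound states and signed densities}

The first lemma constructs an eigenvalue, possibly embedded, by prescribing the eigenfunction as in \cite{NW}.

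\begin{lemma}
\label{lem-bound}
There are $r,\lambda,\rho_0>0$ and $\psi:\ZM^D\to\RM$ with $\psi(0)=1$ and $0<|\psi(x)|\leq e^{-\lambda|x|_1}$ such that the following holds. If $|E-E_0|\leq r$, the potential $w=E-\Delta\psi/\psi$ satisfies $\rho\geq\rho_0$ on $[w_x-r,w_x+r]$ for every $x\in\ZM^D$.
\end{lemma}

\Proof As $\rho$ is continuous almost everywhere, the open set of points near which it is bounded away from zero is dense in $\supp\rho$. It therefore meets $(E_0-2D,E_0+2D)$. Choose $k\in2\pi\ZM/l$ with $l$ odd such that $v_*=E_0-2D\cos k$ lies in this set, say $\rho\geq\rho_0$ on $[v_*-3r,v_*+3r]$. Since $l$ is odd, $|\cos(kn)|$ is bounded away from zero on $\ZM$. Put
$$
\psi(x)\;=\;\prod_{j=1}^D\cos(kx_j)\,e^{-\lambda|x_j|}\;.
$$
Then $\Delta\psi/\psi=2D\cos k+O(\lambda)$ uniformly on $\ZM^D$. For small $\lambda$ this gives $|w_x-v_*|\leq2r$.
\QED

\begin{lemma}
\label{lem-signed}
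For every integer $j\geq1$ there is a real function $\nu$ supported in $[-r,r]$, with $\int\nu=1$ and $\|\nu\|_\infty\leq C^j$, such that
$$
\Theta(\zeta)\;=\;\frac1{-\ii-\zeta}-\int dt\;\frac{\nu(t)}{t-\zeta}\;,\qquad\im\zeta>0\;,
$$
satisfies $|\Theta(\zeta)|\leq C^j/\im\zeta$ for all $\zeta$, and $|\Theta(\zeta)|\leq(C|\zeta|)^j$ for $|\zeta|\leq\frac r4$.
\end{lemma}

\Proof Let $L_n$ be the orthonormal Legendre polynomials of $[1,2]$. They are bounded by $C^n$ on $[-1,2]$. Define $\nu=\kappa\,\chi_{[-r,r]}+\nu_1$, where $\nu_1$ is supported in $[\frac r2,r]$ and is given there by
$$
\nu_1(t)\;=\;\frac r{t^2}\,\sum_{n=0}^jL_n\Big(\frac rt\Big)\int_{|t'|>r}dt'\,\kappa(t')\,L_n\Big(\frac r{t'}\Big)\;.
$$
Then $\|\nu_1\|_\infty\leq C^j$. The substitution $s=r/t$ shows that $\int dt\,(\kappa-\nu)(t)\,t^{-n}=0$ for $0\leq n\leq j$. Furthermore, $\kappa-\nu$ vanishes on $(-\frac r2,\frac r2)$ and $\Theta(\zeta)=\int dt\,\frac{(\kappa-\nu)(t)}{t-\zeta}$. This gives the first bound. The second follows from
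$$
\frac1{t-\zeta}\;=\;\sum_{n=1}^j\frac{\zeta^{n-1}}{t^n}+\frac{\zeta^j}{t^j(t-\zeta)}\;.
$$
\QED

\subsection{Insertion of absorbing sites}

Let $|E-E_0|\leq r$ and let $\eta>0$ be small. The spectral parameter will range over
$$
\Zz(E,\eta)\;=\;\{z\,:\,|\re z-E|\leq\eta\,,\;\;\eta^2\leq\im z\leq\eta\}\;.
$$
Set
$$
m=\log\frac1\eta\;,\qquad\epsilon=m^{-3}\;,\qquad\ell=\lceil(\log m)^2\rceil\;,\qquad j=\Big\lceil\frac m{\sqrt{\log m}}\Big\rceil\;,\qquad B=\{-\ell,\ldots,\ell\}^D\;.
$$
These choices ensure that, as $\eta\downarrow0$,
\begin{equation}
\label{eq-scales}
C^j\Big(\frac C\epsilon\Big)^{2|B|}\;=\;\eta^{-o(1)}\;,\qquad
\Big(\frac Cm\Big)^j+e^{-m^2/2}\;=\;O(\eta^M)\quad\mbox{for every }M\;.
\end{equation}

Let $\gamma$ be the centered Gaussian density of variance $\epsilon^2$, and let $u$ have the law $\gamma$ conditioned on $|u|\leq m\epsilon$. Let the $\xi_x$ be uniform on $[-\epsilon,\epsilon]$, independent of each other and of $u$. With $w$ from Lemma~\ref{lem-bound}, denote by $\mu$ the law of
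$$
v_x\;=\;w_x+u+\xi_x\;,\qquad x\in B\setminus\{0\}\;.
$$
We complete it in two ways at the center of $B$, using $\nu$ from Lemma~\ref{lem-signed}:
$$
\mu_{\rm abs}\;=\;\mu\otimes\delta_{w_0-\ii}\;,\qquad\mu_{\rm re}\;=\;\mu\otimes\nu(t-w_0)\,dt\;.
$$
Both have total mass $1$. The signed measure $\mu_{\rm re}$ has a density of modulus at most $\epsilon^{-|B|}\|\nu\|_\infty$. On its support, $\PM_B=\rho^{\otimes B}$ has density at least $\rho_0^{|B|}$. Hence
\begin{equation}
\label{eq-hat}
\widehat\PM_B\;=\;\PM_B+p\,(\mu_{\rm abs}-\mu_{\rm re})\;,\qquad
p\;=\;\frac{(\epsilon\rho_0)^{|B|}}{\|\nu\|_\infty}\;=\;\eta^{o(1)}\;,
\end{equation}
is a probability measure with $\widehat\PM_B\geq p\,\mu_{\rm abs}$. A site $y$ is called admissible if $y+B$ is contained in $\Lambda$ and does not meet the face carrying $P$. The measures above are moved to $y+B$ by translation.

\begin{proposi}
\label{prop-hidden}
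Let $y$ be admissible, and fix any potential with $\im v\leq0$ outside $y+B$. For every $M$, all $z\in\Zz(E,\eta)$ and all $x\in\Lambda$,
$$
\Big|\int G_{xx}\;d(\mu_{\rm abs}-\mu_{\rm re})\Big|\;\leq\;C_M\,\eta^M\,e^{-c\eta^2|x-y|}\;.
$$
\end{proposi}

\Proof Take $y=0$ and fix the $\xi_x$. By \eqref{eq-Schur}, the integration over $v_0$ yields
$$
F(u)\;=\;a(x)^2\;\Theta(\Sigma-w_0)\;.
$$
This function is holomorphic and bounded on $\{\im u\leq0\}$. Indeed, \eqref{eq-CT}, \eqref{eq-Sigma} and Lemma~\ref{lem-signed} give there
\begin{equation}
\label{eq-crude}
|a(x)|^2\;\leq\;C\eta^{-4}e^{-c\eta^2|x|}\;,\qquad|\Theta(\Sigma-w_0)|\;\leq\;C^j\eta^{-2}\;.
\end{equation}

We claim that $|\Sigma-w_0|\leq C/m$ if $\im u=-\epsilon$ and $|\re u|\leq m\epsilon$. As $\Sigma$ does not depend on $v_0$, we may set $v_0=w_0$. Let $\psi'$ be the restriction of $\psi$ to $\{|x|_\infty<\ell\}$. Then
$$
\varphi\;=\;(K_\Lambda-z)\psi'\;=\;(\Delta+w-E)(\psi'-\psi)+(E-z)\psi'+(v-w)\psi'
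$$
is supported in $B$. It satisfies $|\varphi(0)|\leq2\eta$ and $\|\varphi\|\leq Cm\epsilon$, because $e^{-\lambda\ell}\leq\epsilon$ for small $\eta$. Since $K_\Lambda$ is symmetric, \eqref{eq-Schur} gives $a^t\varphi=w_0-\Sigma$. By \eqref{eq-Sigma}, one has $\epsilon\sum_{x'\in B\setminus\{0\}}|a(x')|^2\leq\im\Sigma\leq|\Sigma-w_0|$. Therefore
$$
|\Sigma-w_0|\;\leq\;2\eta+\|\varphi\|\,\Big(\frac{|\Sigma-w_0|}\epsilon\Big)^{1/2}\;.
$$
It follows that $|\Sigma-w_0|\leq4\eta+\|\varphi\|^2/\epsilon\leq C/m$, as claimed.

Now shift the contour:
$$
\int_\RM du\;\gamma(u)F(u)\;=\;\int_\RM du\;\gamma(u-\ii\epsilon)F(u-\ii\epsilon)\;,\qquad
|\gamma(u-\ii\epsilon)|\;=\;e^{1/2}\gamma(u)\;.
$$
On the right hand side, the claim and Lemma~\ref{lem-signed} give $|\Theta|\leq(C/m)^j$ for $|u|\leq m\epsilon$. On both sides, the set $|u|>m\epsilon$ has Gaussian measure at most $2e^{-m^2/2}$, and there we use \eqref{eq-crude}. Altogether
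$$
\Big|\int_{|u|\leq m\epsilon}du\;\gamma(u)F(u)\Big|\;\leq\;C\eta^{-4}e^{-c\eta^2|x|}\,\Big(\Big(\frac Cm\Big)^j+C^j\eta^{-2}e^{-m^2/2}\Big)\;.
$$
Averaging over the $\xi_x$ and using \eqref{eq-scales} completes the proof.
\QED

\subsection{Variation of the averaged Green function}

For a real function $\sigma$ supported in $I_0$, let $\|\sigma\|_\BV$ be its total variation on $\RM$. Up to a constant, it dominates $\|\sigma\|_1$ and $\|\sigma\|_\infty$.

\begin{proposi}
\label{prop-key}
Let $0<\alpha<\frac12$. There are $C$ and $\eta_0>0$ such that for $|E-E_0|\leq r$, $\eta\leq\eta_0$ and $z,z'\in\Zz(E,\eta)$,
$$
\Big|\int dt\;\sigma(t)\,\big(k_\Lambda(t,z)-k_\Lambda(t,z')\big)\Big|\;\leq\;C\,\|\sigma\|_\BV\,(\eta^\alpha+\vartheta)\;,
$$
where $\vartheta$ is the fraction of sites of $\Lambda$ that are not admissible.
\end{proposi}

\Proof The non-admissible sites contribute at most $2\vartheta\|\sigma\|_\infty$. Divide the admissible ones into $|B|$ classes modulo $(2\ell+1)\ZM^D$. For a class $Y$, the blocks $y+B$ with $y\in Y$ are disjoint. Let $\widehat\EE$ be the expectation under which these blocks are independent with law $\widehat\PM_B$, while the remaining potentials keep their law. Replace $\PM_B$ by $\widehat\PM_B$ one block at a time, and sum the errors of Proposition~\ref{prop-hidden} with $M=2D+2$. For small $\eta$ this gives
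\begin{equation}
\label{eq-replace}
\big|\EE\,G_{xx}-\widehat\EE\,G_{xx}\big|\;\leq\;\eta\;,\qquad x\in\Lambda\;,\;\;z\in\Zz(E,\eta)\;.
\end{equation}
The same bound holds if the potential in one of the blocks is frozen at arbitrary real values. For $y\in Y$, let $\EE_y$ be obtained from $\widehat\EE$ by giving the block $y+B$ its original law $\PM_B$. Up to a total error $C\eta\|\sigma\|_1$, it thus suffices to estimate the variation of the functions
$$
F_y(z)\;=\;\EE_y\int dt\;\frac{\sigma(t)}{t-\Sigma_y(z)}\;.
$$

{\it Flux into the absorbing sites.} Let $\Xi_y(z)$ be the expectation of $\|G\delta_y\|^2$ when the block $y+B$ has the law $\mu_{\rm abs}$ and everything else is distributed as under $\widehat\EE$. By \eqref{eq-hat}, \eqref{eq-Ward}, \eqref{eq-replace} and Wegner's bound,
$$
p\sum_{y\in Y}\Xi_y(z)\;\leq\;\widehat\EE\,\im\Tr G\;\leq\;C|\Lambda|\;.
$$
Fix $s\in(\alpha,\frac12)$. Summing over the classes and using Jensen's inequality gives
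\begin{equation}
\label{eq-flux}
\frac1{|\Lambda|}\sum_{y\;{\rm admissible}}\Xi_y(z)^s\;\leq\;\Big(\frac{C|B|}p\Big)^s\;.
\end{equation}

{\it The derivative.} For $\im t\leq0$, let $f_t=a/(t-\Sigma)$. This is the vector $G\delta_y$ when $v_y=t$. For real $t$, \eqref{eq-Sigma} shows $\|a\|\,\|f_t\|\leq(\im z)^{-1}$. An integration by parts in $t$ therefore yields
\begin{equation}
\label{eq-deriv}
|F_y'(z)|\;=\;\Big|\EE_y\int d\sigma(t)\,\frac{a^ta}{t-\Sigma}\Big|
\;\leq\;\|\sigma\|_\BV\,(\im z)^{s-1}\,\sup_{t\in\RM}\,\EE_y\big(\|a\|\,\|f_t\|\big)^s\;.
\end{equation}

{\it Comparison with the absorbing block.} Freeze the potential outside $y+B$, and set $B'=(y+B)\setminus\{y\}$. By the rank one formula, Lemma~\ref{lem-dec} applies to $a$ and to $f_t$ as functions of $(v_x)_{x\in B'}$. Consider a point where all these variables lie in $\{-\ii,-2\ii\}$. Then $\sum_{x\in B'}|a(x)|^2\leq\im\Sigma$ by \eqref{eq-Sigma}. The second identity of \eqref{eq-Schur} at the site $y$ reads $\Sigma=z-\sum_{|x-y|_1=1}a(x)$. Hence $|\Sigma|\leq|z|+(2D|\Sigma|)^{1/2}$, and so $|\Sigma|\leq C$. The same identity at a neighbor of $y$ expresses $a(y)=1$ as a bounded linear combination of values of $a$ on $B'$. Hence $\im\Sigma\geq c$. These two bounds imply
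$$
M(a)+M(f_t)\;\leq\;C\,M(f_{w_0-\ii})\;,\qquad t\in\RM\;.
$$
Conditionally on $u$, the measure $\mu$ is a product of uniform laws. The Cauchy-Schwarz inequality and both parts of Lemma~\ref{lem-dec}, the first with exponent $2s<1$, now give
$$
\int\big(\|a\|\,\|f_t\|\big)^s\,d\rho^{\otimes B'}\;\leq\;C^{|B|}\,M(f_{w_0-\ii})^{2s}
\;\leq\;\Big(\frac C{\epsilon^2}\Big)^{|B|}\Big(\int\|G\delta_y\|^2\,d\mu_{\rm abs}\Big)^s\;.
$$
Averaging over the frozen potential bounds the supremum in \eqref{eq-deriv} by $(C/\epsilon^2)^{|B|}\,\Xi_y(z)^s$. Together with \eqref{eq-flux} and \eqref{eq-scales}, this shows
$$
\frac1{|\Lambda|}\sum_{y\;{\rm admissible}}|F_y'(z)|\;\leq\;\|\sigma\|_\BV\,(\im z)^{s-1}\,\eta^{-o(1)}\;,\qquad z\in\Zz(E,\eta)\;.
$$
Join $z$ to $z'$ by two vertical segments and a horizontal one at height $\eta$. The integral along this path is at most $\|\sigma\|_\BV\,\eta^{s-o(1)}$, and $s>\alpha$.
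\QED

\section{Proofs of the main results}
\label{sec-proofs}

\ProofOf{Theorem~\ref{theo-exact}}
As $\nn_0=N\Nn_N$, formula \eqref{eq-exact} follows from Propositions~\ref{prop-count} and \ref{prop-average}. The bound in \eqref{eq-half} follows from $\|\Arg U^E_N\|\leq\pi$, and the identity is contained in Proposition~\ref{prop-count}.
\QED

\ProofOf{Theorem~\ref{theo-stat}}
Fix $E$, and set $c_n=n\Nn_n(E)$ and $c_0=0$. Remove the fiber $n+1$ from $H_{n+l+1}$. Lemma~\ref{lem-ind} and stationarity give $c_n+c_l\leq c_{n+l+1}\leq c_n+c_l+1$. So $n\mapsto c_{n-1}$ is superadditive and $n\mapsto c_{n-1}+1$ is subadditive. By Fekete's lemma, $x=\Nn(E)$ exists and
\begin{equation}
\label{eq-Fekete}
c_{n-1}\;\leq\;nx\;\leq\;c_{n-1}+1\;,\qquad n\geq1\;.
\end{equation}
This implies the uniform convergence. Lemma~\ref{lem-ind} also gives $c_{N-1}\leq\nn_t\leq c_N$ for $t>0$, and $c_N\leq\nn_t\leq c_{N-1}+1$ for $t<0$. By Proposition~\ref{prop-average}, the number $b=N(\Rr_N(E)+\Dd_N(E))$ therefore satisfies
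$$
c_{N-1}+c_N\;\leq\;2b\;\leq\;c_{N-1}+c_N+1\;.
$$
Using \eqref{eq-Fekete} for $n=N$ and $n=N+1$, as well as $0\leq c_{N-1}\leq N-1$, one finds
$$
2(Nx-b)\;\leq\;\min\{1,Nx\}+1-x\;,\qquad
2(b-Nx)\;\leq\;\min\{1,N(1-x)\}+x\;.
$$
For $x\in[0,1]$ both right hand sides are at most $2-\frac1N$. This proves \eqref{eq-stat}.

For the optimality, let $\Mm$ consist of the functions of $\omega\in\ZM/N\ZM$, with the uniform average as trace. Take $V_n=0$. Take $T_n(\omega)=\frac\delta4$ if $n+\omega\equiv1$, and $T_n(\omega)=\lambda$ otherwise, with $\delta$ small and $\lambda$ large. Up to an error $\frac\delta2$ in norm, the infinite chain is a direct sum of blocks of length $N$. Each block has the simple lowest eigenvalue $\lambda e_N$, where $e_N=-2\cos\frac\pi{N+1}$. At $E=\lambda e_N+\delta$ one thus has $\Nn(E)=\frac1N$. For $\omega=0$, the matrix $H_N$ is a single block. As $\delta\downarrow0$, its count $\nn_t(E)$ tends to $1$ for $t<0$ and to $0$ for $t>0$. For $\omega\neq0$, the blocks in $H_N$ are shorter, so that $H_N-E\geq c\lambda$ with $c=c(N)>0$. The count then vanishes for $t>-c\lambda$ and is at most $1$ otherwise. Letting $\delta\downarrow0$ and then $\lambda\to\infty$, Proposition~\ref{prop-average} gives $\Rr_N(E)\to\frac1{2N^2}$.
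\QED

\ProofOf{Theorem~\ref{theo-DOS}}
Let $N\geq2$ and take $\Lambda=\{1,\ldots,N\}\times\{-L,\ldots,L\}^d$, with $P$ on the layer $N$. By \eqref{eq-CT} and the resolvent identity, $k_\Lambda(t,z)$ converges as $L\to\infty$ to
$$
k_N(t,z)\;=\;\frac1{\pi N}\sum_{n=1}^N\EE\;\im\,\langle y_n|(K-z)^{-1}|y_n\rangle\Big|_{v_{y_n}=t}\;,\qquad y_n=(n,0)\;,
$$
where $K=H_N-\ii P$. By Lemma~\ref{lem-res}, $k_N$ extends to real $z$ and $|\partial_{\im z}k_N|\leq C^N$. The bound $k_N\leq C$ of Lemma~\ref{lem-Wegner} then extends as well. Set $h^\sigma_N(z)=\int dt\,\sigma(t)k_N(t,z)$ and $h_N=h_N^\rho$. Since $\im(K-E)^{-1}=X^E(X^E)^*$,
$$
h_N(E)\;=\;\frac1{\pi N}\,\|X^E\|_2^2\;=\;\frac1{2\pi}\,\Tt(S^E_N)\;.
$$
By \eqref{eq-Lloyd} and Proposition~\ref{prop-average}, $h_N(E+\ii\eta)$ is the Poisson integral of $d\Rr_N$. Let $h(E+\ii\eta)$ be that of $d\Nn$. An integration by parts and Theorem~\ref{theo-stat} give
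\begin{equation}
\label{eq-coarse}
|h_N(E+\ii\eta)-h(E+\ii\eta)|\;\leq\;\frac1{N\eta}\;.
\end{equation}

{\it Energies in $\Oo$.} Let $I\subset\Oo$ be compact, and cover it by finitely many intervals to which Proposition~\ref{prop-key} applies. In the limit $L\to\infty$, one gets for $E\in I$ and $\eta\leq\eta_0$
\begin{equation}
\label{eq-step}
|h^\sigma_N(z)-h^\sigma_N(z')|\;\leq\;C\,\|\sigma\|_\BV\Big(\eta^\alpha+\frac{(\log\log\frac1\eta)^2}N\Big)\;,\qquad z,z'\in\Zz(E,\eta)\;.
\end{equation}
Apply this with $\eta,\eta^2,\eta^4,\ldots$ until the imaginary part drops below $e^{-C_1N}$. This takes at most $C\log N$ steps. If $C_1$ is large, the bound on $\partial_{\im z}k_N$ shows that the remaining step to the real axis costs at most $C\|\sigma\|_1/N$. Hence
$$
|h^\sigma_N(E)-h^\sigma_N(E+\ii\eta)|\;\leq\;C\,\|\sigma\|_\BV\Big(\eta^\alpha+\frac{(\log N)^3}N\Big)\;.
$$
Moreover, $|h_N-h^\sigma_N|\leq C\|\rho-\sigma\|_1$ because $k_N$ is bounded. Define
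$$
\omega(\delta)\;=\;\inf_\sigma\big(\|\rho-\sigma\|_1+\delta\,\|\sigma\|_\BV\big)\;.
$$
This function is concave and tends to $0$ as $\delta\downarrow0$. If $\rho$ has bounded variation, then $\omega(\delta)\leq C\delta$. We have shown
\begin{equation}
\label{eq-fine}
|h_N(E)-h_N(E+\ii\eta)|\;\leq\;C\,\omega\Big(\eta^\alpha+\frac{(\log N)^3}N\Big)\;.
\end{equation}
Use \eqref{eq-fine} for two values of $\eta$ and let $N\to\infty$. By \eqref{eq-coarse}, the limit $h(E)=\lim_{\eta\downarrow0}h(E+\ii\eta)$ exists on $I$, and $|h(E)-h(E+\ii\eta)|\leq C\omega(\eta^\alpha)$. Combining this with \eqref{eq-step} for $z=E+\ii\eta$, $z'=E'+\ii\eta$ and $\eta=|E-E'|$, again in the limit $N\to\infty$, gives
$$
|h(E)-h(E')|\;\leq\;C\,\omega(|E-E'|^\alpha)\;,\qquad E,E'\in I\;.
$$
Finally, \eqref{eq-coarse} and \eqref{eq-fine} with $\eta=N^{-1/(1+\alpha)}$ yield
$$
\sup_{E\in I}|h_N(E)-h(E)|\;\leq\;C\,\omega\big(N^{-\frac\alpha{1+\alpha}}\big)+N^{-\frac\alpha{1+\alpha}}\;.
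$$

{\it Band edges and gaps.} Let $\beta(E)=\max\{0,\,2D-\dist(E,\supp\rho)\}$, so that $\Oo=\{\beta>0\}$. The equation for $X^E$ reads
$$
(E-v)X^E\;=\;\Delta X^E+\tfrac12\,W(\one+U^E_N)\;.
$$
Hence $\|(E-v)X^E\|_2\leq2D\|X^E\|_2+1$. If $\dist(E,\supp\rho)\geq2D+1$, this gives $\|X^E\|_2\leq1$ and $h_N(E)\leq\frac1N$. The other energies form a bounded set. For them, square the inequality and use $\|X^E\|_2^2\leq CN$ to obtain
$$
\int dt\;\big((t-E)^2-4D^2\big)\,\rho(t)\,k_N(t,E)\;\leq\;C\,N^{-1/2}\;.
$$
On $\supp\rho$ the bracket is at least $-C\beta(E)$, and it exceeds $\delta$ where $|t-E|>2D+\delta$. The remaining part of $\supp\rho$ has Lebesgue measure at most $2(\beta(E)+\delta)$. As $\rho\,k_N$ is bounded,
$$
h_N(E)\;\leq\;C\big(\beta(E)+\delta\big)+\frac C\delta\,\big(\beta(E)+N^{-1/2}\big)\;.
$$
Optimizing over $\delta$ shows that $h_N(E)\leq C(\beta(E)+N^{-1/2})^{1/2}$ for all $E\in\RM$. In particular, $h\leq C\beta^{1/2}$ on $\Oo$. Extend $h$ by zero outside $\Oo$; it is then continuous on $\RM$.

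For each $\beta_0>0$, the set $\{\beta\geq\beta_0\}$ is a compact subset of $\Oo$, so $h_N\to h$ uniformly on it. On its complement, $|h_N-h|\leq C(\beta_0+N^{-1/2})^{1/2}$. Thus $h_N\to h$ uniformly on $\RM$. Since $\Rr_N'=h_N$ and $\Rr_N\to\Nn$, it follows that $\Nn\in C^1(\RM)$ and $\Nn'=h$. The statements for $\rho$ of bounded variation follow from $\omega(\delta)\leq C\delta$.
\QED

\begin{thebibliography}{BCKP}
\small

\bibitem[AM]{AM} M.~Aizenman, S.~Molchanov, {\sl Localization at large disorder and at extreme energies: an elementary derivation}, Commun. Math. Phys. {\bf 157} (1993).

\bibitem[AW]{AW} M.~Aizenman, S.~Warzel, {\sl Random Operators}, (AMS, Providence, 2015).

\bibitem[Bot]{Bot} R.~Bott, {\sl On the iteration of closed geodesics and the Sturm intersection theory}, Commun. Pure Appl. Math. {\bf 9} (1956).

\bibitem[BCKP]{BCKP} A.~Bovier, M.~Campanino, A.~Klein, J.~F.~Perez, {\sl Smoothness of the density of states in the Anderson model at high disorder}, Commun. Math. Phys. {\bf 114} (1988).

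\bibitem[CGK]{CGK} J.-M.~Combes, F.~Germinet, A.~Klein, {\sl Lifshitz tails estimate for the density of states of the Anderson model}, RIMS K\^oky\^uroku Bessatsu {\bf B27} (2011).

\bibitem[CFS]{CFS} F.~Constantinescu, J.~Fr\"ohlich, T.~Spencer, {\sl Analyticity of the density of states and replica method for random Schr\"odinger operators on a lattice}, J. Stat. Phys. {\bf 34} (1984).

\bibitem[DS]{DS} F.~Delyon, B.~Souillard, {\sl The rotation number for finite difference operators and its properties}, Commun. Math. Phys. {\bf 89} (1983).

\bibitem[DFS]{DFS} M.~Disertori, L.~Fresta, L.~Schonlau, {\sl Density of states for random Schr\"odinger operators with linearly correlated heavy-tailed disorder}, arXiv:2611.30529.

\bibitem[DKM]{DKM} D.~R.~Dolai, M.~Krishna, A.~Mallick, {\sl Regularity of the density of states of random Schr\"odinger operators}, Commun. Math. Phys. {\bf 378} (2020).

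\bibitem[DSW]{DSW} N.~Doll, H.~Schulz-Baldes, N.~Waterstraat, {\sl Spectral Flow: A Functional Analytic and Index-Theoretic Approach}, (De Gruyter, Berlin, 2023).

\bibitem[FK]{FK} T.~Fack, H.~Kosaki, {\sl Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. {\bf 123} (1986).

\bibitem[GM]{GM} F.~Gesztesy, K.~A.~Makarov, {\sl The $\Xi$ operator and its relation to Krein's spectral shift function}, J. Anal. Math. {\bf 81} (2000).

\bibitem[GSV]{GSV} J.~Gro{\ss}mann, H.~Schulz-Baldes, C.~Villegas-Blas, {\sl Oscillation theory for the density of states of high dimensional random operators}, Int. Math. Res. Not. {\bf 2019}, 4579--4602; arXiv:1706.07498.

\bibitem[JM]{JM} R.~Johnson, J.~Moser, {\sl The rotation number for almost periodic potentials}, Commun. Math. Phys. {\bf 84} (1982).

\bibitem[KM]{KM} W.~Kirsch, B.~Metzger, {\sl The integrated density of states for random Schr\"odinger operators}, Proc. Sympos. Pure Math. {\bf 76} (2007).

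\bibitem[KMS]{KMS} V.~Kostrykin, K.~A.~Makarov, A.~Skripka, {\sl The Birman-Schwinger principle in von Neumann algebras of finite type}, J. Funct. Anal. {\bf 247} (2007).

\bibitem[LW]{LW} X.~Li, L.~Wu, {\sl The fibered rotation number for ergodic symplectic cocycles and its applications: I. Gap Labelling Theorem}, arXiv:2503.19845.

\bibitem[Llo]{Llo} P.~Lloyd, {\sl Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian}, J. Phys. C {\bf 2} (1969).

\bibitem[MvN]{MvN} F.~J.~Murray, J.~von~Neumann, {\sl On rings of operators}, Ann. Math. {\bf 37} (1936).

\bibitem[NW]{NW} J.~von~Neumann, E.~Wigner, {\sl \"Uber merkw\"urdige diskrete Eigenwerte}, Phys. Z. {\bf 30} (1929).

\bibitem[OAI]{OAI} OpenAI, {\sl Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three}, preprint (2026), github.com/openai/math.

\bibitem[SB]{SB} H.~Schulz-Baldes, {\sl Rotation numbers for Jacobi matrices with matrix entries}, Math. Phys. Electron. J. {\bf 13} (2007).

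\bibitem[SU]{SU} H.~Schulz-Baldes, L.~Urban, {\sl Space versus energy oscillations of Pr\"ufer phases for matrix Sturm-Liouville and Jacobi operators}, arXiv:1907.11494.

\bibitem[ST]{ST} B.~Simon, M.~Taylor, {\sl Harmonic analysis on ${\rm SL}(2,\RM)$ and smoothness of the density of states in the one-dimensional Anderson model}, Commun. Math. Phys. {\bf 101} (1985).

\bibitem[Weg]{Weg} F.~Wegner, {\sl Bounds on the density of states in disordered systems}, Z. Phys. B {\bf 44} (1981).

\end{thebibliography}

\end{document}
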